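# Mixing SRB measures on the large Rössler attractor

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently small $a$ and every $b\in[a,1]$, we find a positive measure set of $c$ for which the large Rössler attractor, the closure of the unstable manifold of the period-one orbit, is the support of an SRB measure. The flow is Bernoulli for this measure, and almost every point of the ball of radius $c/2$ about the origin is generic for it. The proof needs no computer assistance. We also give quantitative lower bounds on the measure of the set of SRB parameters, one of which sharpens Caby's theorem near $(0.2,0.2,5.7)$.

## 1. Results

The Rössler system is
$$\dot x=-y-z,\qquad \dot y=x+ay,\qquad \dot z=b+z(x-c).\tag{1}$$

We use the definitions of [C]. An *SRB measure* is an ergodic invariant probability with a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. Its *basin* is the set of points generic for it. A *strange attractor* is a compact invariant set that attracts a nonempty open set and has a dense orbit with a positive exponent.

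Let $S(a,b)$ be the set of $c$ for which (1) has a strange attractor supporting an SRB measure whose basin has positive volume. For sets of parameters, $|\cdot|$ denotes inner Lebesgue measure.

**Previous work.** Zgliczyński [Z] and Wilczak, Serrano and Barrio [WSB] proved topological chaos with computer assistance. Fowler and McGuinness [FM] derived an approximate return map by formal asymptotics as $c\to\infty$.

The best result on SRB measures, and to our knowledge the only one, is due to Caby [C]. He found $c_*$ with $|c_*-5.7|<5.47\cdot10^{-5}$ such that
$$|S(0.2,0.2)\cap(c_*-\varepsilon,c_*+\varepsilon)|>0\quad\text{for every }\varepsilon>0.$$
His attractors are small attractors of high period, created at a computer-verified homoclinic tangency. As he points out, they are not identified with the large attractor seen in simulations. His theorem gives no mixing, and no bound on the size of the basin or of the parameter set.

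**New results.** For small $a$ and $a\le b\le1$, put
$$L_0=\tfrac32\log\bigl(a^{-3/2}/b\bigr),\qquad c_0=(2\pi a)^{-3/2}L_0^{-1/2}.$$
This range includes $b=0.2$ and $b=a$. Note that $c_0\to\infty$ as $a\to0$.

**Theorem A.** *There are $a_0,\chi_0>0$ such that, whenever $0<a\le a_0$ and $a\le b\le1$, the following hold for a positive measure set of $c\in[6c_0,7c_0]$.*

1. *The flow has a saddle periodic orbit $\Gamma$ turning once around the $z$-axis, and $\mathcal A=\overline{W^u(\Gamma)}$ is a strange attractor. It carries a unique SRB measure $\mu$. The support of $\mu$ is all of $\mathcal A$, and its positive exponent is at least $\chi_0$.*
2. *Lebesgue almost every point of the ball $x^2+y^2+z^2\le c^2/4$ is in the basin of $\mu$.*
3. *The flow is Bernoulli, and in particular mixing, with respect to $\mu$.*
4. *The return map to $\{y=0,\ x>0\}$, with the induced measure, has exponential decay of correlations and satisfies the central limit theorem for Hölder observables.*

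**Theorem B.** *There is $\kappa>0$ such that:*

1. *$|S(0.2,0.2)\cap(c_*-\varepsilon,c_*+\varepsilon)|\ge\kappa\varepsilon^2$ for all small $\varepsilon>0$;*
2. *$|S(a,b)\cap[6c_0,7c_0]|\ge\kappa c_0$ for all small $a>0$ and all $b\in[a,1]$. In particular, $|S(a,b)|\to\infty$ as $a\to0$.*

Only Theorem B(1) uses the computations of [C]. The constant $a_0$ is not explicit, so Theorem A makes no claim at $a=0.2$. The existence of an SRB measure at $(0.2,0.2,5.7)$ itself remains open.

The main step is Proposition 2. It shows that the rescaled return map converges, with all derivatives, to the Ricker map $u\mapsto u+\alpha-e^u$. This allows us to use Wang–Young theory, as was done for relaxation oscillators in [GWY]. Further arguments identify the support, control the basin, and prove mixing. Mixing requires a second-order expansion, because to first order the return time is cohomologous to a constant.

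## 2. Results used

**(WY) Rank one attractors** [WY1–WY4]. Let $I$ be a compact interval and $Q=I\times[-w_0,w_0]$. Let $T_{\alpha,n}:Q\to\operatorname{int}Q$ be embeddings that converge as $n\to\infty$, in $C^3$ jointly in $(u,w,\alpha)$, to $(F(u,w,\alpha),0)$. Write $f_\alpha=F(\cdot,0,\alpha)$ and $f=f_{\alpha_*}$. Assume:

- (H1) $f(I)\subset\operatorname{int}I$; $f$ has negative Schwarzian derivative and a single critical point $0$, which is nondegenerate; all its periodic orbits are repelling; and some $f^k(0)$ is a fixed point $p$.
- (H2) $\frac{d}{d\alpha}(f_\alpha^k(0)-p_\alpha)\ne0$ at $\alpha_*$, where $p_\alpha$ continues $p$.
- (H3) $\partial_wF(0,0,\alpha_*)\neq0$.
- (H4) $\sup_Q|\det DT_{\alpha,n}|\big/\inf_Q|\det DT_{\alpha,n}|$ is uniformly bounded.

Then there is $\chi>0$, depending only on $f$, such that for each neighbourhood $U$ of $\alpha_*$ and all large $n$, the following hold for $T=T_{\alpha,n}$ and a positive measure set of $\alpha\in U$:

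- Almost every $q\in Q$ satisfies $\limsup_j\frac1j\log\|DT^j(q)\|\ge\chi$.
- $T$ has finitely many SRB measures, and their basins cover almost all of $Q$.
- Each mixing SRB measure has exponential decay of correlations and satisfies the central limit theorem for Hölder observables.

The planar theory is in [WY1], condition (H4) is as in [WY2], and [WY3, WY4] treat intervals as well as circles.

**(P) Pesin theory** [BP]. Let $\nu$ be an SRB measure of a smooth area-contracting planar embedding.

- Typical local unstable manifolds lie in $\operatorname{supp}\nu$, and the conditional measures on them are equivalent to length.
- The stable manifolds of typical points fill a set of positive area. Its points are generic for $\nu$ and have the same top exponent as $\nu$.
- The entropy of $\nu$ equals its positive exponent.
- For some iterate of the map, $\nu$ splits into finitely many mixing SRB measures.

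**(Y) Yomdin's estimate** [Y]. Consider a family of maps from a neighbourhood of $Q$ into $Q$, bounded in $C^k$ for each $k$. Given $\chi>0$, there is $\varepsilon>0$ with the following property. If $T$ is in the family and $\gamma\subset Q$ is a smooth compact arc with $\operatorname{diam}T^n\gamma<\varepsilon$ for all $n\ge0$, then
$$\limsup_n\tfrac1n\log\operatorname{length}(T^n\gamma)\le\chi/2 .$$
Indeed, the reparametrisation lemma for $T^m$ bounds this rate by $\frac1k\log^+\|DT\|+\frac1m\log C_k$, at a scale depending only on the $C^k$ norm of $T^m$.

**(BCS) Homoclinic classes** [BCS, §§1, 3]. Let $\nu$ be a hyperbolic SRB measure of a $C^\infty$ diffeomorphism $T$ of a closed surface.

- (a) A transitive compact invariant set carries at most one such measure. This extends [RRTU].
- (b) Every ergodic measure of positive entropy on $\operatorname{supp}\nu$ is homoclinically related to $\nu$.
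- (c) Given finitely many periodic orbits homoclinically related to $\nu$, there is a Hölder, entropy-preserving coding by an irreducible countable Markov shift. The measure $\nu$ lifts to it, the given orbits lift to periodic orbits, and $\log\|DT|E^u\|$ lifts to a bounded Hölder function.

Our maps are orientation-preserving embeddings of a disc, so they extend to diffeomorphisms of the sphere and (BCS) applies.

**(LLS) Suspensions** [LLS, Part 1]. Take an equilibrium measure of a bounded Hölder potential of finite pressure on an irreducible countable Markov shift. Suspend it under a Hölder roof bounded away from $0$ and $\infty$. Then either the suspension flow is Bernoulli, or all lengths of closed orbits lie in one discrete subgroup of $\mathbb R$.

**(B) Berger's theorem** [B]. There are $\delta_0,\kappa_0>0$ such that every family within $C^2$ distance $\delta_0$ of $(X,Y)\mapsto(X^2+t,0)$, jointly in $(X,Y,t)$, has an SRB measure for a set of $t\in[-2,1]$ of measure at least $\kappa_0$.

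Strange attractors, SRB measures and generic points pass from an iterate of a return map to the flow by averaging and suspension; see [C, §3]. Finally, we use an argument going back to Benedicks and Carleson [BC].

**Lemma 1.** *Let $T$ be a planar embedding with $|\det DT|\le\frac12$, and let $\Lambda$ be compact and invariant. Let $\mathcal D$ be a Jordan domain on whose closure all iterates are defined. If $\partial\mathcal D$ consists of finitely many arcs, each lying in $\Lambda$ or in the stable manifold of a point of $\Lambda$, then $\Lambda$ attracts $\mathcal D$.*

*Proof.* The area of $T^n\mathcal D$ tends to $0$, so all its points are within $o(1)$ of its boundary. That boundary is within $o(1)$ of $\Lambda$. ∎

## 3. The singular limit

Write $c=c_0\alpha^{3/2}$. We allow complex $\alpha$ with $|\alpha-3.45|\le0.1$. Using principal branches, define
$$L=\tfrac32\log\frac{c}{4\pi b},\qquad h=(L/c)^{1/3},\qquad R=c\,(1+h^2/2),$$
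$$A=2\pi ach,\qquad \beta=2bh^3=\frac{L}{2\pi}e^{-2L/3}.$$

All limits are taken as $a\to0$, uniformly in $b\in[a,1]$ and in $\alpha$. We have
$$L\sim L_0\asymp\log(1/a),\quad \operatorname{Im}L=O(1),\quad |\arg c|,|\arg h|\le0.05,\quad A=\alpha(L/L_0)^{1/3}\to\alpha .$$
The symbol $\mathfrak e$ denotes any quantity that is $O(a^\delta)$ for some fixed $\delta>0$. Thus $h$, $1/c$, $e^{-L/3}$, $\sqrt\beta$ and $L\mathfrak e$ are all $\mathfrak e$.

On $\Sigma=\{y=0,\ x>0\}$, introduce coordinates $(u,w)$ by
$$x=R+\frac{u}{2h},\qquad z=\frac{\sqrt\beta}{2h^2}(1+w)e^{u/2}.\tag{2}$$

**Proposition 2.** *Fix a bounded set in the $(u,w)$-plane. For small $a$ and $\alpha\in[3.4,3.5]$, the first return map $T=T_\alpha$ to $\Sigma$ is an analytic embedding of this set, and the following hold there.*

*(i) In every $C^k$ norm, jointly in $(u,w,\alpha)$,*
$$T_\alpha(u,w)\longrightarrow\bigl(u+\alpha-(1+w)e^u,\ 0\bigr).$$

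*(ii) $\det DT=\exp\bigl((a-c)\tau_0+O(1)\bigr)$, where $\tau_0=\tau_0(a)\to2\pi$.*

*(iii) For fixed $n$, a cycle $(u_j,w_j)_{j=1}^n$ of $T$ has flow period*
$$n\tau_1-\frac{A}{4cL}\Bigl(\sum_ju_j+o(1)\Bigr),$$
*where $\tau_1=\tau_1(a,b,c)\to2\pi$ does not depend on the cycle.*

*Proof.* In polar coordinates $x=r\cos\theta$, $y=r\sin\theta$, the system becomes
$$\frac{dr}{d\theta}=\frac{ar\sin^2\theta-z\cos\theta}{D},\qquad \frac{dz}{d\theta}=\frac{b+z(r\cos\theta-c)}{D},\tag{3}$$
where
$$D=\dot\theta=1+a\sin\theta\cos\theta+\frac{z\sin\theta}{r}.$$
Along a solution, put $u=2h(r-R)$ and $Z=2h^2z$.

Take complex initial data $(u_0,w)$ in a fixed bounded set, and put $m=(1+w)e^{u_0}$. We solve (3) along the broken line
$$0\to2h\to2\pi-2h\to2\pi$$
in the complex $\theta$-plane.

Let $M=10+\sup(|u_0|+|m|)$. We work on the maximal initial part of the path on which
$$|u|\le M,\qquad |Z|\le|L|.\tag{4}$$
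The estimates below improve both inequalities strictly, so the solution exists along the whole path. Implied constants may depend on $M$. Under (4), we have $r=c(1+\mathfrak e)$ and $z/r=O(h)$, so $D=1+\mathfrak e$.

For $\theta=hs$ or $\theta=2\pi+hs$, with $s\in[-2,2]$, Taylor's formula and $ch^3=L$ give
$$u'=-Z+\mathfrak e,\qquad Z'=\bigl(L\phi'(s)+\tfrac u2+\mathfrak e\bigr)Z+\beta(1+\mathfrak e),\qquad \phi(s)=\frac s2-\frac{s^3}6.\tag{5}$$
Define
$$g(s)=\sqrt\beta\,e^{L\phi(s)}=\sqrt{L/2\pi}\;e^{-L(s-1)^2(s+2)/6}.$$
By Laplace's method, with integrals over $[0,2]$,
$$\int g\to1,\quad\int|g|\to1,\quad L\int(s-1)^2g\to1,\quad\int|s-1|^j|g|=O(|L|^{-j/2}).\tag{6}$$

*Step 1: from $0$ to $2h$.* For $0\le\sigma\le s\le2$ we have $\phi(s)-\phi(\sigma)\le\frac13$. In the variation of constants formula for (5), the source term therefore contributes $O(\beta e^{L/3})=\mathfrak e$. Hence
$$Z(s)=(1+w)e^{u_0/2}\,g(s)\exp\Bigl(\tfrac12\int_0^su\Bigr)+\mathfrak e .$$
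In particular $|Z|\le C|g|+\mathfrak e=O(|L|^{1/2})$, and $|u(s)-u_0|\le C\int_0^s|g|+\mathfrak e$.

Integrating the last inequality and using (6) gives $\int_0^1|u-u_0|\to0$. Thus $\int_0^su=u_0+O(|s-1|)+o(1)$, and
$$Z(s)=m\,g(s)\bigl(1+O(|s-1|)+o(1)\bigr)+\mathfrak e,\qquad u(s)=u_0-m\int_0^sg+o(1).\tag{7}$$
So $|u|\le M-9$ on this piece, $u(2)=u_0-m+o(1)$, and $Z(2)=\mathfrak e$.

*Step 2: from $2h$ to $2\pi-2h$.* Put $K=|ch^2|=|L/h|$. On this segment,
$$\operatorname{Re}h\le\operatorname{Re}(\theta/2)\le\pi-\operatorname{Re}h,\qquad|\operatorname{Im}(\theta/2)|\le|\operatorname{Im}h|.$$
It follows that $|\sin(\theta/2)|\ge0.9|h|$ and $|\arg\sin(\theta/2)|\le|\arg h|$. Since $r-c=\frac12ch^2(1+o(1))$, we can write
$$c-r\cos\theta=2r\sin^2(\theta/2)\,(1-\eta),\qquad|\eta|\le\tfrac13 .$$
This number has modulus at least $K$ and argument at most $\pi/4$ in absolute value.

Let $\sigma$ be arclength, so that $d\theta/d\sigma=1+\mathfrak e$. Then $d|z|/d\sigma\le2b-\frac K2|z|$, and
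$$|z|\le|z_1|e^{-K\sigma/2}+4b/K,\tag{8}$$
where the initial value $z_1$ satisfies $|h^2z_1|=\mathfrak e$. Using $|\sin\theta|\le C(|h|+\sigma)$, we obtain
$$Z=\mathfrak e,\qquad |h|\int|z|\,d\sigma=\mathfrak e,\qquad\int|z\sin\theta|\,d\sigma=\mathfrak e.\tag{9}$$
Also
$$\frac{du}{d\theta}=\frac A\pi(1+\mathfrak e)\sin^2\theta+O(|hz|).$$
Thus $u$ moves by less than $4$ along the segment, and its total increment is $A+\mathfrak e$.

At the endpoint, the first term of (8) is smaller than every power of $a$. Since $b\ge a$, we have $Z=O(b/c)=O(\beta)$ there.

*Step 3: from $2\pi-2h$ to $2\pi$.* For $-2\le\sigma\le s\le0$ we have $\phi(s)\le\phi(-2)$ and $\phi(s)-\phi(\sigma)\le\frac13$. Hence $Z=O(\beta e^{L/3})=\mathfrak e$ on this piece. So $u=\bar u+\mathfrak e$, where $\bar u$ is the final value of $u$.

Since $\phi$ is odd, variation of constants shows that the final value of $Z$ is
$$O(\beta)+\sqrt\beta\int_0^2(1+\mathfrak e)\,g(s)\,e^{s\bar u/2}\,ds=\sqrt\beta\,\bigl(e^{\bar u/2}+o(1)\bigr).$$
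In the coordinates (2), the endpoint is therefore
$$\bar u=u_0+A-m+o(1),\qquad\bar w=o(1).$$

*Proof of (i).* The endpoint is holomorphic in $(u_0,w,\alpha)$, and the convergence is uniform on complex neighbourhoods. Cauchy's estimates give convergence in $C^k$. For real data $D>0$, so this is the first return map to a transverse section, and hence an embedding.

*Proof of (ii).* From now on the data are real. Let $D_0=1+a\sin\theta\cos\theta$ and $\tau_0=\int_0^{2\pi}d\theta/D_0$. We have
$$\frac1D-\frac1{D_0}=-(1+\mathfrak e)\,\frac{z\sin\theta}{c}.$$
By (9) and Step 3, the return time is
$$\tau=\tau_0-\frac1{2c}\Bigl(\int_0^2sZ\,ds+\mathfrak e\Bigr)=\tau_0+O(1/c),\tag{10}$$
where the integral is over the piece in Step 1.

Since $y=0$ at both ends, equations (1) give
$$\int x\,dt=-a\int y\,dt=a\Bigl(\bar x-x_0+\int z\,dt\Bigr)=O(a/h)=o(1).$$
By Liouville's formula, the Jacobian in the coordinates $(x,z)$ is $(x_0/\bar x)\exp\int(a+x-c)\,dt$. The Jacobian of (2) is a constant times $e^{u/2}$. This proves (ii).

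*Proof of (iii).* On the piece in Step 1, $u(2)=\bar u-A+\mathfrak e$. Put $d=u_0+A-\bar u$. By (5), (6) and (7),
$$\int_0^2Z=d+\mathfrak e,\qquad\int_0^2(s-1)^2Z=\frac{d+o(1)}L .$$
Integrating the second equation of (5), and then using the first, gives
$$\int_0^2(s^2-1)Z=\frac1L\int_0^2uZ+\mathfrak e=\frac{u_0^2-(\bar u-A)^2}{2L}+\mathfrak e .$$
The identity $s=1+\frac12(s^2-1)-\frac12(s-1)^2$ now yields
$$\int_0^2sZ=d\Bigl(1-\frac1{2L}\Bigr)+\frac{u_0^2-(\bar u-A)^2}{4L}+o(1/L).$$
Around an $n$-cycle, the numbers $d$ sum to $nA$, and the numbers $u_0^2-(\bar u-A)^2$ sum to $2A\sum u_j-nA^2$. Substituting in (10) proves (iii). ∎

## 4. The Ricker family

Let
$$f_\alpha(u)=u+\alpha-e^u,\qquad I=[-15,3],\qquad Q=I\times[-0.01,0.01].$$
For $\alpha\in[3.4,3.5]$, the function $u+\alpha-(1+w)e^u$ is concave in $u$ and maps $Q$ into $[-14,2.6]$. So for small $a$, the map $T$ sends a fixed neighbourhood of $Q$ into $\operatorname{int}Q$.

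The only critical point of $f_\alpha$ is $0$, and $f_\alpha''(0)=-1$. The Schwarzian derivative is
$$-\frac{e^u+e^{2u}/2}{(1-e^u)^2}<0 .$$
The fixed point $p_\alpha=\log\alpha$ has multiplier $1-\alpha$. Put $v_j=f_\alpha^j(0)$.

**Lemma 3.** *There is $\alpha_*\in(3.4,3.5)$ at which (H1) and (H2) hold with $k=4$. For $f=f_{\alpha_*}$, the interval $J=[v_2,v_1]$ contains $[-5.2,2.4]$. For every $\delta>0$ there is $n_0$ such that $f^{n_0}(J')\supset J$ for every interval $J'\subset I$ of length at least $\delta$.*

*Proof.* We have $v_1=\alpha-1$ and $v_2=2\alpha-1-e^{\alpha-1}$. To within $0.01$:

| $\alpha$ | $v_2$ | $v_3$ | $v_4$ | $\log\alpha$ |
|---|---|---|---|---|
| 3.4 | −5.22 | −1.83 | 1.41 | 1.22 |
| 3.5 | −6.18 | −2.68 | 0.75 | 1.25 |

So $v_4=p_\alpha$ at some $\alpha_*\in(3.4,3.5)$.

Let primes denote derivatives in $\alpha$. On $[3.4,3.5]$ we have $v_2'=2-e^{\alpha-1}<-9$, and hence $v_2<-5.2$ and $v_3<-1.7$. The recursion $v_{j+1}'=1+(1-e^{v_j})v_j'$ gives $v_3'<-7$ and $v_4'<-4$. Since $p_\alpha'>0$, condition (H2) holds.

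We have $f(J)=J$. Every orbit enters $J$, because $f\le v_1$ everywhere and $f(u)\ge u+2$ for $u\le0$. By Singer's theorem [MS], a nonrepelling cycle would attract $0$ or an endpoint of $J$. These three points land on the repelling fixed point $p$. This proves (H1).

Such a map has no wandering intervals, so every nontrivial interval has an iterate containing $0$ [MS]. Four steps later, and from then on, its iterates contain $p$. Applying the same fact again gives an iterate containing $[0,p]$. The next four images of $[0,p]$ are
$$[p,v_1],\qquad[v_2,p],\qquad[v_3,v_1],\qquad J.$$
Uniformity of $n_0$ follows by considering a finite partition of $I$ into intervals shorter than $\delta/2$. ∎

For $\alpha>2$, the map $f_\alpha$ has the two-cycle
$$q_\pm=\log\bigl(\alpha(1\pm\xi)\bigr),\qquad\text{where}\quad\alpha=\frac1\xi\log\frac{1+\xi}{1-\xi}=2\Bigl(1+\frac{\xi^2}3+\frac{\xi^4}5+\cdots\Bigr).\tag{11}$$
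Here $\xi\in(0,1)$ is an analytic function of $\alpha$, and $\xi\to0$ as $\alpha\to2$. At $\alpha_*$ this cycle is repelling.

For $\alpha$ in a fixed small interval $U\ni\alpha_*$ and small $a$, the fixed point and the two-cycle therefore continue to saddle orbits $\mathbf p$ and $\mathbf q$ of $T$, analytic in $\alpha$. Their local invariant manifolds depend continuously on the map in $C^1$, including at the noninvertible limit. In that limit the local unstable manifolds lie in $\{w=0\}$, and the local stable manifolds are transverse to it.

**Lemma 4.** *If $U$ and $a$ are small, then $\mathbf p$ and $\mathbf q$ are homoclinically related.*

*Proof.* By Lemma 3, points arbitrarily near $p$ are mapped to $q_+$ by an iterate of $f$. The derivative of that iterate is nonzero, since the critical orbit does not contain $q_+$.

Let $v^\dagger\in(p,v_1)$ satisfy $f(v^\dagger)=v_3$. This point is not on the critical orbit. So points arbitrarily near $q_+$ are mapped to $v^\dagger$, and then to $p$, with nonzero derivative.

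Both connections are transverse intersections for the limit map, so they persist for $T$. ∎

## 5. The attractor: parts 1 and 4 of Theorem A

Proposition 2 and Lemma 3 verify (H1)–(H4); in (H3), the derivative is $-1$. We choose constants in the following order.

1. Take $\chi$ from (WY).
2. Take $\varepsilon$ from (Y), for all maps $T_\alpha$ with $\alpha\in[3.4,3.5]$ and $a$ small.
3. Take $n_0$ from Lemma 3, with $\delta=\varepsilon/2$.
4. Choose a small $\eta<\varepsilon/4$ and shrink $U$ so that, for small $a$, two things hold on the strip $Q_\eta=I\times[-\eta,\eta]$. First, $T^{n_0}(u,w)$ is within $0.1$ of $(f^{n_0}(u),0)$. Second, $W^s_{\rm loc}(\mathbf p)$ crosses the strip inside $\{1<u<3/2\}$.

For small $a$ we also have $T(Q)\subset Q_\eta$ and $0<\det DT\le\frac12$.

Apply (WY) along arbitrary sequences $(a_n,b_n)$ with $a_n\to0$ and $b_n\in[a_n,1]$. It follows that for all small $a$ and all $b\in[a,1]$, its conclusions hold for a positive measure set $\Delta\subset U$. The corresponding values $c=c_0\alpha^{3/2}$ lie in $[6c_0,7c_0]$.

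Fix $\alpha\in\Delta$. By (WY) and (P), every SRB measure of $T$ in $Q$ has positive exponent at least $\chi$. Choose $N$ so that all of them split into mixing SRB measures of $T^N$, and call these $\nu_1,\dots,\nu_l$. Put $\Lambda=\overline{W^u(\mathbf p)}$.

**Each $\operatorname{supp}\nu_i$ contains $\Lambda$.** Let $\gamma\subset\operatorname{supp}\nu_i$ be a typical local unstable arc. At almost every point of $\gamma$, the tangent vector grows under $T$ at exponential rate at least $\chi$. By Fatou's lemma, so does the length of $T^n\gamma$.

By (Y), some $T^n\gamma$ has diameter at least $\varepsilon$. It lies in $Q_\eta$, so its projection to the $u$-axis has length at least $\varepsilon/2$. The projection of $T^{n+n_0}\gamma$ then contains $[-5,2]$. This arc therefore joins the two sides of $W^s_{\rm loc}(\mathbf p)$ within $Q_\eta$.

On each side, take a short subarc with just one endpoint on $W^s_{\rm loc}(\mathbf p)$. In Hartman–Grobman coordinates, the iterates of these two subarcs under $T^{2N}$ accumulate on the whole of the two branches of $W^u_{\rm loc}(\mathbf p)$. So the compact $T^N$-invariant set $T^{n+n_0}(\operatorname{supp}\nu_i)$ contains $\Lambda$. Since $T\Lambda=\Lambda$, the claim follows.

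**Some $\operatorname{supp}\nu_i$ equals $\Lambda$.** By Lemma 4, $\mathbf p$ has a homoclinic point. So an arc of $W^u(\mathbf p)$ and an arc of $W^s_{\rm loc}(\mathbf p)$ bound a Jordan domain $\mathcal D\subset Q$. By Lemma 1, $\Lambda$ attracts $\mathcal D$.

By (WY), some point of $\mathcal D$ is generic for an SRB measure, which must then be supported in $\Lambda$. After relabelling, $\operatorname{supp}\nu_1=\Lambda$.

**There is only one $\nu_i$.** The set $\operatorname{supp}\nu_i$ is transitive for $T^N$ and carries both $\nu_i$ and $\nu_1$. By (BCS)(a), $\nu_i=\nu_1$.

Thus $T$ has a unique SRB measure $\nu$ in $Q$. It is mixing, its support is $\Lambda$, and its basin contains almost all of $Q$. A $\nu$-typical orbit is dense in $\Lambda$ and has a positive exponent. Since $\Lambda$ attracts $\mathcal D$, it is a strange attractor.

Let $\mu$ be the suspension of $\nu$, and let $\Gamma$ be the orbit through $\mathbf p$. Return times are less than $7$, so part 1 holds with $\chi_0=\chi/7$. Part 4 follows from (WY).

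## 6. The basin: part 2 of Theorem A

The flow saturation of a null subset of $Q$ has zero volume. So it suffices to prove the following lemma.

**Lemma 5.** *For small $a$ and $\alpha\in[3.4,3.5]$, almost every orbit starting in the ball $x^2+y^2+z^2\le c^2/4$ meets $Q$.*

*Proof. Leaving the central region.* Let $z_*\le2/c$ be the smaller root of $az^2-cz+b=0$. Then $O=(az_*,-z_*,z_*)$ is an equilibrium. In the coordinates $(X,Y,\zeta)=(x,y,z)-O$,
$$\dot X=-Y-\zeta,\qquad\dot Y=X+aY,\qquad\dot\zeta=z_*X-(c-x)\zeta .$$
Let $\omega$ satisfy $\omega^2-a\omega+1=0$, and put $W=X+\omega Y$ and $\rho=|W|$. Then $\dot W=\omega W-\zeta$ and $\rho=r(1+O(a))+O(1/c)$. While $\rho\le0.7c$, we have, for almost every time,
$$\bigl|\dot\rho-\tfrac a2\rho\bigr|\le|\zeta|,\qquad\frac d{dt}|\zeta|\le\frac{4\rho}c-\frac c4|\zeta|.$$
In particular, $|\zeta(t)|\le ce^{-ct/4}+12/c$. Since $ac^2\to\infty$, the functions $V_\pm=\rho\pm8|\zeta|/c$ satisfy
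$$\dot V_-\ge\tfrac a4\rho+|\zeta|,\qquad\dot V_+\le aV_+.\tag{12}$$

Suppose $\rho$ never reaches $0.6c$. Then the orbit is bounded and $\int_0^\infty(\rho+|\zeta|)\,dt<\infty$, so it converges to $O$. The first inequality in (12) also holds for the linearised system, and shows that $O$ has an eigenvalue with positive real part. By the centre-stable manifold theorem, the orbits converging to $O$ form a null set.

Every other orbit reaches $\rho=0.6c$. Initially $V_+\le0.51c$, so by (12) this takes time at least $a^{-1}\log(0.6/0.51)$. By then $z=O(1/c)$. During the next seven time units, $\rho$ changes by $o(c)$ and $\dot\theta=1+o(1)$. The orbit therefore reaches $\theta\equiv-\pi$ with
$$r\ge0.55c,\qquad u=2h(r-R)\le-6,\qquad|z|\le1.\tag{13}$$

*Spiralling outwards.* Start from (13) and follow one turn, for as long as $c/2\le r\le R$ and $|Z|\le L$. Then $D=1+\mathfrak e$.

For $2h\le|\theta|\le\pi$ we have $r\cos\theta-c\le-ch^2$, so the decay estimate (8) applies. For $|\theta|\le2h$ we have $r\cos\theta-c\le R\cos\theta-c$. Thus $|Z|$ is a subsolution of the second equation of (5) with $u$ replaced by $0$.

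Apply the linear estimates of Steps 2, 3, 1 and 2, in that order. They give $|Z|=O(\beta)$ at $s=-2$, then $|Z|\le\sqrt\beta(1+o(1))$ at $s=0$, and then $|Z|\le(1+o(1))g+\mathfrak e$ for $s\in[0,2]$. Over the whole turn,
$$|Z|=O(\sqrt L),\qquad2h\int|z|\,d\theta\le1+o(1),$$
and $|z|\le1$ at the end.

In the equation for $u$, the nonnegative term $2har\sin^2\theta/D$ has integral between $A/2-o(1)$ and $A+o(1)$ over the turn. Hence $u$ never falls by more than $2$ or rises by more than $4$, and the assumed bounds hold strictly throughout. The net gain in $u$ is at least $A/2-1-o(1)>\frac12$.

After finitely many turns, the orbit is at $\theta\equiv-\pi$ with $-6<u\le-2$ and $|z|\le1$. By Steps 2 and 3, half a turn later it meets $\Sigma$ with $u$ increased by $A/2+o(1)$ and with $w=o(1)$. This point lies in $Q$. ∎

## 7. The flow is Bernoulli: part 3 of Theorem A

Let $\varrho(\alpha)$ be the flow period of $\mathbf q$ divided by that of $\mathbf p$. It is analytic on $U$. By (11), $q_++q_--2p_\alpha=\log(1-\xi^2)$. Proposition 2(iii) therefore gives
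$$c_0L_0\bigl(\varrho(\alpha)-2\bigr)\longrightarrow-\frac{\log(1-\xi(\alpha)^2)}{8\pi\sqrt\alpha}.$$
The right side is analytic and positive on $(2,\infty)$, and tends to $0$ as $\alpha\to2$. So it is not constant on $U$, and for small $a$ neither is $\varrho$. After removing countably many points from $\Delta$, we may assume that $\varrho(\alpha)$ is irrational.

By Lemma 4, a transitive horseshoe contains $\mathbf p$ and $\mathbf q$. It lies in $\overline{W^u(\mathbf p)}=\operatorname{supp}\nu$. Applying (BCS)(b) to its measure of maximal entropy shows that $\mathbf p$ and $\mathbf q$ are homoclinically related to $\nu$.

Take the coding in (BCS)(c) for these two orbits. By Ruelle's inequality and the entropy formula in (P), the lift of $\nu$ is an equilibrium measure for $-\log\|DT|E^u\|$, with pressure zero. The return time lifts to a Hölder roof.

The symbolic flow has two closed orbits whose lengths have irrational ratio, so it is Bernoulli by (LLS). The Rössler flow with the measure $\mu$ is a factor of it, and is therefore Bernoulli by Ornstein's theorem. This completes the proof of Theorem A. ∎

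## 8. Proof of Theorem B

**Lemma 6.** *There is $\delta_1>0$ with the following property. Let $G_t$ be a smooth family of embeddings of $[-4,4]^2$, within $C^2$ distance $\delta_1$ of $(X^2+t,0)$ for $(X,Y,t)\in[-4,4]^3$. Then, for a set of $t$ of measure at least $\kappa_0$, the map $G_t$ has an SRB measure whose basin has positive area and whose support is a strange attractor.*

*Proof.* Cut off the perturbation, leaving it unchanged on $[-3,3]^3$, and apply (B). For $t\ge-2$, orbits with $|X|\ge5/2$ escape. So the resulting measure is supported in $\{|X|\le5/2,\ |Y|\le1\}$ and is an SRB measure of $G_t$. Also $|\det DG_t|\le\frac12$, so its basin has positive area by (P).

In a Pesin block, choose a small quadrilateral bounded by two stable and two unstable arcs of typical points [BCS, §2]. The iterates of its boundary stay in $[-3,3]^2$. By induction, so do the iterates of its interior. Lemma 1 shows that the support attracts this interior. A typical orbit is dense in the support and has a positive exponent. ∎

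**Proof of B(1).** At $c_*$, Caby verifies a generically unfolding quadratic homoclinic tangency of a dissipative saddle, together with the nonresonance conditions for smooth linearisation [C, Proposition 5.1 and Remark 3.2]. Let $\lambda>1$ be the square of its unstable multiplier.

The renormalisation theorem ([PT, §3.4], [MV, §2]) provides parametrisations $c=c_n(t)$, for $t\in[-4,4]$, with
$$|c_n(t)-c_*|\le C\lambda^{-n},\qquad|c_n'(t)|\ge C^{-1}\lambda^{-2n}.$$
It also provides coordinates in which an iterate of the return map converges, in $C^2$ on compact sets, to $(X_1,X_2)\mapsto(X_2,X_2^2+t)$.

Put $(X,Y)=(X_2,\delta X_1)$ with $\delta$ small and fixed. The limit becomes $(X^2+t,\delta X)$, so Lemma 6 applies for all large $n$. Given a small $\varepsilon$, take the least $n$ with $C\lambda^{-n}<\varepsilon$. The resulting parameters lie within $\varepsilon$ of $c_*$ and have measure at least $\kappa_0C^{-1}\lambda^{-2n}\ge\kappa\varepsilon^2$. ∎

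**Proof of B(2).** We first renormalise the Ricker family. Let $\lambda_\alpha=1-\alpha$, and let $\Phi_\alpha$ be the entire linearising function at $p_\alpha$:
$$f_\alpha(\Phi_\alpha(v))=\Phi_\alpha(\lambda_\alpha v),\qquad\Phi_\alpha(0)=p_\alpha,\qquad\Phi_\alpha'(0)=1 .$$
By Lemma 3, $\Phi_{\alpha_*}$ has a real zero. This zero is simple, because the real critical points of $\Phi_{\alpha_*}$ have values among $v_1,v_2,v_3,p$. Let $v(\alpha)$ be its continuation.

Near $(0,\alpha_*)$, write $f_\alpha^4(u)=\Phi_\alpha(\psi(u,\alpha))$ with $\psi(0,\alpha_*)=0$. Then $\psi_u(0,\alpha)=0$. The numbers
$$k_1=\tfrac12\psi_{uu}(0,\alpha_*),\qquad k_2=\psi_\alpha(0,\alpha_*)$$
are nonzero by (H1) and (H2).

Consequently there are parameters $\alpha_n=\alpha_*+O(|\lambda_{\alpha_*}|^{-n})$ with $\lambda_{\alpha_n}^n\psi(0,\alpha_n)=v(\alpha_n)$. Put $\ell_n=\lambda_{\alpha_n}^n\Phi'_{\alpha_n}(v(\alpha_n))$. For complex $u=O(\ell_n^{-1})$ and $\alpha-\alpha_n=O(\ell_n^{-2})$, Taylor's formula gives
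$$f_\alpha^{n+4}(u)=\Phi_\alpha\bigl(\lambda_\alpha^n\psi(u,\alpha)\bigr)=\ell_n\bigl(k_1u^2+k_2(\alpha-\alpha_n)\bigr)+o(\ell_n^{-1}).$$
In the variables $X=k_1\ell_nu$ and $t=k_1k_2\ell_n^2(\alpha-\alpha_n)$, these maps converge to $X^2+t$ locally uniformly on $\mathbb C^2$, and hence in $C^2$.

Fix a large $n$, and then put $w=\delta Y$ with $\delta$ small and fixed. By Proposition 2, the family $T_\alpha^{n+4}$ in the variables $(X,Y,t)$ satisfies the hypothesis of Lemma 6 for all small $a$ and all $b\in[a,1]$.

This gives a set of $\alpha\in[3.4,3.5]$ of measure at least $\kappa_0/|k_1k_2\ell_n^2|$, a bound independent of $a$ and $b$. Since $dc/d\alpha\ge c_0$, the claim follows. ∎
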